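\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Projections and bases for Chebyshev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the largest projection constant of an $n$-dimensional
Haar space on an interval has exact order $\log n$, and that every
such space has a basis with condition number $O(\log^4 n)$. Both
results come from a weak-type estimate for the reproducing kernel,
with a constant independent of the space, its dimension, and the
underlying measure.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of S. M. Lozinskii \cite{Lo48}, the Fourier partial sum
operator has the smallest uniform norm among all projections onto the
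trigonometric polynomials of degree at most $k$. In terms of the
dimension $n=2k+1$, this norm is
\begin{equation}\label{lebesgue}
\int_0^{2\pi}\left|\frac{\sin(n\theta/2)}{\sin(\theta/2)}\right|
\frac{d\theta}{2\pi}=\frac{4}{\pi^2}\log n+O(1).
\end{equation}
Linear approximation by polynomials is therefore within a logarithmic
factor of best approximation. Most of the qualitative theory of best
approximation extends to \emph{Haar spaces}, that is, $n$-dimensional
spaces of continuous real functions on an interval or a circle whose
nonzero members have at most $n-1$ zeros. (See \cite{Ch66} or
\cite{KS66}.) This leads to the question of how large the norm of a
minimal projection onto a Haar space can be. M. I. Kadets and
M. G. Snobar \cite{KS71} proved the bound $\sqrt n$ for arbitrary
$n$-dimensional spaces, and D. R. Lewis \cite{Le78} obtained
$n^{|1/2-1/p|}$ for subspaces of $L^p$. We have found no bounds of
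smaller order for general Haar spaces in the published literature.

We will show that the trigonometric polynomials are the worst case, up
to an absolute constant. Only sign changes will matter. An
$n$-dimensional space $V$ of real functions on a set $X\subset\R$ is
called a \emph{weak Chebyshev space} if no $f\in V$ takes nonzero
values of alternating signs at $n+1$ points $x_0<\dots<x_n$. Haar
spaces have this property, a circle being cut open to an interval.
Other examples are polynomials with an arbitrary positive weight,
M\"untz polynomials, and splines with arbitrary knots. We call a finite
positive Borel measure on $X$ \emph{admissible} if no nonzero member of
$V$ vanishes almost everywhere.

\begin{theorem}\label{main}
Let $X\subset\R$ be compact, and let $V\subset C(X)$ be a weak
Chebyshev space of dimension $n\ge2$.
\begin{itemize}
\item[(i)] There is a projection from $C(X)$ onto $V$ of norm at most
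$10\log n$. It may be taken to be a weighted least squares fit at
finitely many points.
\item[(ii)] If $\mu$ is admissible and $1\le p<\infty$, there is a
projection from $L^p(\mu)$ onto $V$ of norm at most
$(10\log n)^{|1-2/p|}$.
\item[(iii)] There is a basis $f_1,\dots,f_n$ for $V$ such that, for
all real $c_1,\dots,c_n$,
\[
\max_j|c_j|\le\Big\|\sum_{j=1}^n c_jf_j\Big\|_\infty\le
1000\,(\log n)^4\max_j|c_j|.
\]
\end{itemize}
The order $\log n$ is best possible in {\rm(i)}, and in {\rm(ii)} when
$p=1$.
\end{theorem}

Part (iii) says that the unit ball of every Haar space is within
polylogarithmic Banach--Mazur distance of a cube. We do not know the
optimal power of the logarithm in (iii), nor in (ii) when $p\ne1,2$.
For background on minimal projections and their relation to condition
numbers, we refer to \cite{CP70} and \cite{Fo08}.

All three parts will be deduced from the following estimate, in which
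the dimension does not appear.

\begin{theorem}\label{kernel}
Let $X\subset\R$ be compact, $V\subset C(X)$ a weak Chebyshev space,
and $\nu$ an admissible probability measure. Set
$K(x,y)=\sum_j\varphi_j(x)\varphi_j(y)$, where $(\varphi_j)$ is an
orthonormal basis for $V$ in $L^2(\nu)$. Then
\[
(\nu\times\nu)\{(x,y):|K(x,y)|>\lambda\}\le\frac{10}{\lambda}
\qquad\text{for every }\lambda>0.
\]
\end{theorem}

Thus $K$ is no larger in distribution than a multiple of $1/|x-y|$ on
the unit square, although there is in general no Christoffel--Darboux
formula. For instance, the eigenvectors belonging to the $n$ largest
eigenvalues of an $N\times N$ Jacobi matrix with positive off-diagonal
entries span a weak Chebyshev space \cite{GK02}. The corresponding
spectral projection therefore has at most $10N/\varepsilon$ entries of
modulus greater than $\varepsilon$, whether or not there is a spectral
gap.

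That projection constants are controlled by the integrals of $|K|$ was
shown by H.~K\"onig and N. Tomczak-Jaegermann
\cite[Proposition 2.2]{KT94}, following an idea of Lewis. We replace
their duality argument by a fixed point argument, which also gives (ii)
and (iii). There is a parallel in graph theory, where the entrywise
absolute value of the projection onto the cut space has been estimated
in \cite{SRS18} and \cite{GNS26}; see \cite{ER26} for the use of such
an estimate in choosing a single set of weights.

The main step towards Theorem~\ref{kernel} is a crossing inequality:
given four consecutive intervals, the integral of $K^2$ cannot be large
over both $I_1\times I_3$ and $I_2\times I_4$. To prove it, we expand a
determinant in terms of random loops. The expansion is a variant of
R. Kenyon's formula for the double-dimer model with an $SL_2$
connection \cite{Ke14}. Its positivity comes from T. Lam's
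Grassmannian version \cite{La15} of the Temperley--Lieb immanants of
B.~Rhoades and M.~Skandera \cite{RS05}.

\section{Preliminaries}

We write $\|\cdot\|$ for the operator norm between Hilbert spaces,
$\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $|P|$ for the matrix
with entries $|P_{xy}|$. Vectors in $\R^N$ are viewed as functions on
$\{1,\dots,N\}$.

The number of sign changes of a function does not increase if we
compose it with a nondecreasing change of variable, multiply it by a
positive function, or replace it by the list of its integrals over
consecutive disjoint intervals. These operations therefore preserve the
weak Chebyshev property whenever they preserve the dimension. The first
includes deleting and repeating points.

Let $V\subset\R^N$ be a weak Chebyshev space of dimension $n$, and let
$W$ be an $n\times N$ matrix whose rows form an orthonormal basis for
$V$. We denote its columns by $v_1,\dots,v_N$ and its maximal minor
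with column set $S$ by $\Delta_S$. By a theorem of Gantmacher and
Krein (see \cite[Chapter V]{GK02} or \cite{Ka17}), the nonzero numbers
$\Delta_S$ all have the same sign. We choose $W$ so that
$\Delta_S\ge0$.

We place the points $1,\dots,N$ in this order on the equator of a
sphere. A pairing of some of them is \emph{noncrossing} if the pairs
can be joined by disjoint arcs in one hemisphere. The next result is
contained in Theorems 2.1 and 3.1 of \cite{La15}, the former of which
relies on work of A. Postnikov \cite{Po06}.

\begin{theorem}\label{Lam}
If all $\Delta_S$ are nonnegative, then there are numbers
$F(\tau,E)\ge0$, indexed by noncrossing pairings $\tau$ and subsets $E$
of $\{1,\dots,N\}$, such that
\[
\Delta_S\Delta_T=\sum_\tau F(\tau,S\cap T)
\]
for all $n$-element sets $S$ and $T$. The sum extends over the
noncrossing pairings of the symmetric difference $S\triangle T$ that
match $S\setminus T$ with $T\setminus S$.
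\end{theorem}

By a \emph{loop system} we mean a finite, possibly empty, family of
disjoint simple closed curves on the sphere, meeting the equator
transversally and only at the points $1,\dots,N$. Suppose a matrix
$g_x\in SL_2(\R)$ is attached to each point $x$. The \emph{monodromy}
of a loop $\gamma$ is the product, from left to right, of a factor
$g_x$ for each southward crossing at $x$ and a factor $g_x^{-1}$ for
each northward crossing. Its trace, written $\tr\gamma$, depends on
neither the starting point nor the orientation.

\begin{lemma}\label{loops}
There is a random loop system $\mathcal C$, taking finitely many values
and with a law depending only on $W$, such that
\[
\det\Big(\sum_{x=1}^N v_xv_x^T\otimes g_x\Big)
=\E\prod_{\gamma\in\mathcal C}\frac{\tr\gamma}{2}
\]
for all $g_1,\dots,g_N\in SL_2(\R)$.
\end{lemma}

\begin{proof}
The matrix on the left is $\mathbf WG\mathbf W^T$, where $G$ is block
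diagonal with blocks $g_x$, and $\mathbf W$ is the tensor product of
$W$ with the $2\times2$ identity matrix. We order the columns $(x,c)$,
$c\in\{1,2\}$, of $\mathbf W$ lexicographically and apply the
Cauchy--Binet formula twice.

The maximal minor of $\mathbf W$ with columns
$(S\times\{1\})\cup(T\times\{2\})$ vanishes unless $|S|=|T|=n$. In
that case it equals $(-1)^\iota\Delta_S\Delta_T$, up to a fixed sign,
where $\iota$ is the number of pairs $(x,y)\in S\times T$ with $y<x$.
Put $E=S\cap T$ and $U=S\triangle T$, and label the points of $U$ by
$c(x)=1$ on $S\setminus T$ and $c(x)=2$ on $T\setminus S$. Call a
point of $U$ odd or even according to its position in $U$. If we
interchange different labels at two neighbouring points of $U$, then
$\iota$ changes by $\pm(1+2d)$, where $d$ is the number of points of
$E$ between them. Hence, modulo $2$ and up to a constant depending
only on $E$ and $U$, $\iota$ is the number of odd points with label
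$1$.

Every pair of a noncrossing pairing of $U$ consists of an odd point $o$
and an even point $e$. By Theorem~\ref{Lam}, our minor therefore equals
\[
\pm\sum_\tau F(\tau,E)\prod_{(o,e)\in\tau}J_{c(o),c(e)},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Here $\tau$ runs through all noncrossing pairings of $U$, and the sign
depends only on $E$ and $U$. This expression also vanishes when
$|S|\ne|T|$.

The minor of $G$ with rows given by $(E,U,c)$ and columns given by
$(E',U',c')$ is zero unless $E=E'$ and $U=U'$, and then it is
$\prod_{x\in U}(g_x)_{c(x),c'(x)}$. The determinant is thus the sum
over $E,U,\tau,\tau'$ of
\[
F(\tau,E)F(\tau',E)\sum_{c,c'}\prod_{(o,e)\in\tau}J_{c(o),c(e)}
\prod_{x\in U}(g_x)_{c(x),c'(x)}\prod_{(o,e)\in\tau'}J_{c'(o),c'(e)}.
\]
Drawing $\tau$ in the northern and $\tau'$ in the southern hemisphere,
we get a loop system, and the sum over $c,c'$ factors over its loops.
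Consider a loop through $o_1,e_1,\dots,o_l,e_l,o_{l+1}=o_1$, with
$(o_i,e_i)\in\tau$. Since $J^Tg^TJ=g^{-1}$ in $SL_2(\R)$, its factor is
\[
\tr\prod_{i=1}^l Jg_{e_i}J^Tg_{o_{i+1}}^T
=\tr\prod_{i=1}^l g_{e_i}g_{o_{i+1}}^{-1},
\]
which is the trace of its monodromy. We give $(E,U,\tau,\tau')$ the
weight $2^kF(\tau,E)F(\tau',E)$, where $k$ is the number of loops.
Taking every $g_x$ to be the identity, we see that the weights add up
to $1$.
\end{proof}

We will use Lemma~\ref{loops} for one particular family of matrices.
Remove four points of the equator, different from $1,\dots,N$. They
divide it into consecutive arcs $I_1,\dots,I_4$. For $s,t>0$, set
\[
w=\sqrt{st(s+t+st/4)},\qquad \alpha=\frac t2+\frac ws,\qquad
\beta=\frac t2-\frac ws,
\]
so that $\alpha+\beta=t$ and $\alpha\beta=-t-t^2/s$. To every point of
$I_k$ we attach the matrix $h_k$, where $h_2$ is the identity and
\begin{equation}\label{hk}
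h_1=\begin{pmatrix}1&\sqrt s\\0&1\end{pmatrix},\qquad
h_3=\begin{pmatrix}1&0\\-\sqrt s&1\end{pmatrix},\qquad
h_4=\begin{pmatrix}1+\alpha&-t/\sqrt s\\t/\sqrt s&1+\beta\end{pmatrix}.
\end{equation}
These matrices have determinant $1$, and each of the four matrices
$M_k=h_kh_{k+1}^{-1}$, with $h_5=h_1$, has trace $2$.

Monodromy now defines a representation of the fundamental group of the
punctured sphere, based at the north pole. The loop $\gamma_k$ that
goes south through $I_k$ and returns through $I_{k+1}$ surrounds one
puncture and has monodromy $M_k$. We call a simple closed curve
\emph{essential} if it has two punctures on each side. All other simple
closed curves have trace $2$.

Let $\mathcal R$ be the ring of functions $\phi=\phi'+w\phi''$, where
$\phi'$ and $\phi''$ are real polynomials in $s,t$. This representation
is unique because $w$ is not a rational function. We write $[\phi]$ for
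the part of $\phi'$ of degree at most $2$. Since $w^2$ has no terms of
degree less than $3$, the map $\phi\mapsto[\phi]$ is multiplicative
modulo terms of degree at least $3$. We define a linear functional
$\Phi$ on $\mathcal R$, depending only on $[\phi]$, by
\[
\Phi(1)=0,\qquad \Phi(s)=\Phi(t)=2,\qquad
\Phi(s^2)=\Phi(t^2)=24,\qquad \Phi(st)=-12.
\]
If $\ell$ and $\ell'$ are two different members of $\{s,t,-s-t\}$, then
\begin{equation}\label{tripod}
\Phi(\ell^2)=24\qquad\text{and}\qquad\Phi(\ell\ell')=-12.
\end{equation}
The reason for introducing $\Phi$ is that it does not detect how an
essential curve winds around the punctures.

\begin{lemma}\label{traces}
If $\gamma$ is essential, then $\phi=\tr\gamma-2$ belongs to
$\mathcal R$, the polynomial $[\phi]$ has no constant term, its linear
part is one of $s$, $t$, $-s-t$, and $\Phi(\phi)=2$.
\end{lemma}

\begin{proof}
Every essential curve is the image of a curve representing
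$\gamma_1\gamma_2$ under an orientation preserving homeomorphism that
fixes the fourth puncture. Up to isotopy, such a homeomorphism is a
product of the two standard half twists of the first three punctures
and their inverses. (See Sections 1.3 and 9.1 of \cite{FM12}.) Hence
$\tr\gamma=\tr(M_1'M_2')$, where $(M_1',M_2',M_3')$ is obtained from
$(M_1,M_2,M_3)$ by finitely many of the Artin moves
\[
(M_1,M_2,M_3)\mapsto(M_1M_2M_1^{-1},M_1,M_3),\qquad
(M_1,M_2,M_3)\mapsto(M_1,M_2M_3M_2^{-1},M_2)
\]
and their inverses. Under these moves, the three matrices and their
product keep trace $2$.

Put $(x,y,z)=(\tr M_1M_2,\tr M_2M_3,\tr M_1M_3)$. The identity
$\tr(gh)+\tr(gh^{-1})=\tr g\,\tr h$ in $SL_2(\R)$ gives the classical
relation
\[
\tr(M_1M_2M_1^{-1}M_3)=4-\tr(M_1M_2M_1M_3)
=4-xz+\tr(M_2M_3^{-1})=8-xz-y.
\]
Thus the first move sends $(x,y,z)$ to $(x,z,8-xz-y)$. In the same
way, the second sends it to $(8-xy-z,y,x)$. If we write
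$\phi_1,\phi_2,\phi_3$ for $x-2,y-2,z-2$ in a suitable order, then each
move or inverse move is, up to a permutation, the involution
\begin{equation}\label{vieta}
(\phi_1,\phi_2,\phi_3)\mapsto
(\phi_1,\phi_2,-\phi_3-2\phi_1-2\phi_2-\phi_1\phi_2).
\end{equation}

We claim that at every stage the $\phi_i$ lie in $\mathcal R$, the
$[\phi_i]$ have no constant terms, their linear parts are $s,t,-s-t$ in
some order, and $\Phi(\phi_i)=2$. By \eqref{hk}, the initial triple is
\[
(s,\ t,\ -s-t-st/2+w),
\]
which has these properties. The map \eqref{vieta} does not change the
linear parts, because their sum is zero. By \eqref{tripod}, the value
of $\Phi$ at the new entry is $-2-4-4+12=2$. The claim follows by
induction.
\end{proof}

\section{Proof of the kernel estimate}

We begin with an inequality for the blocks of the orthogonal projection
$P=W^TW$ onto a weak Chebyshev space $V\subset\R^N$. With the arcs
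$I_1,\dots,I_4$ as above, we set $P_{jk}=\chi_{I_j}P\chi_{I_k}$, where
$\chi_I$ denotes multiplication by the characteristic function of $I$.
Since $\|P-\frac12\|=\frac12$, we have
\begin{equation}\label{half}
\|\chi_IP\chi_{I'}\|\le\tfrac12\quad\text{if }I\cap I'=\emptyset,
\qquad\text{and}\qquad \|\tfrac12-P_{jj}\|\le\tfrac12.
\end{equation}

\begin{lemma}\label{blocks}
Set $a=\|P_{13}\|_2^2$, $b=\|P_{24}\|_2^2$, and
$\eta=\|P_{14}P_{43}\|_2^2$. Then
\begin{equation}\label{four}
6ab\le a+b+\sqrt{ab}+2\sqrt{a\eta}+2\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ be the determinant in Lemma~\ref{loops}, formed with the
matrices \eqref{hk}. By Lemmas~\ref{loops} and \ref{traces},
$Z\in\mathcal R$. We compute $\Phi(Z)$ in two ways.

First we expand the determinant directly. Let $A,B,C,D$ be the sums of
$v_xv_x^T$ over $I_1,I_2,I_3,I_4$, respectively. These matrices are
positive semidefinite with sum $1$, and $\tr AC=a$, $\tr BD=b$. Fix
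$\theta>0$, let $t=\theta s$, and put $A'=A-\theta D$ and
$C'=C-\theta D$. Taking a Schur complement, we get
\[
Z=\det\begin{pmatrix}1+\alpha D&\sqrt s\,A'\\-\sqrt s\,C'&1+\beta D\end{pmatrix}
=\det\big(1+\theta s(D-(1+\theta)D^2)\big)\det(1+sR)
\]
for small $s$, where $R=(1+\alpha D)^{-1}A'(1+\beta D)^{-1}C'$. The
trace of a product of symmetric matrices is unchanged when the factors
are permuted cyclically or reversed. Since $\alpha,\beta=O(\sqrt s)$,
it follows that
\[
\tr R=\tr A'C'-(\alpha+\beta)\tr DA'C'+(\alpha^2+\beta^2)\tr D^2A'C'
+\alpha\beta\tr DA'DC'+O(s^{3/2}).
\]
Here $\alpha+\beta=\theta s$ and $\alpha\beta=-\theta(1+\theta)s$.
Consequently, $\log Z=q_1s+q_2s^2+O(s^{5/2})$, where
\[
q_1=\theta\tr(D-(1+\theta)D^2)+\tr A'C'=a+\theta b
\]
and
\begin{align*}
q_2={}&-\tfrac12\theta^2\tr\big((D-(1+\theta)D^2)^2\big)-\theta\tr DA'C'\\
&+\theta(1+\theta)\tr(2D^2A'C'-DA'DC')-\tfrac12\tr\big((A'C')^2\big).
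\end{align*}
When we multiply out, the terms with $\theta^3$ and $\theta^4$ cancel,
and the coefficient of $\theta^2$ is
\[
\tr\Big(-\tfrac12(D-D^2)^2+(D^2-D^3)(A+C)-\tfrac12\big(D(A+C)\big)^2\Big)
=-\tfrac12\tr\big((DB)^2\big).
\]
Thus $q_2=-\frac12a_2+\kappa\theta-\frac12b_2\theta^2$, where
$a_2=\tr((AC)^2)\ge0$, $b_2=\tr((DB)^2)\ge0$, and
\begin{equation}\label{kappa}
\kappa=\tr\big(-ADC+2AD^2C-ADCD+ACDC+ADAC\big).
\end{equation}
On the ray $t=\theta s$, a polynomial multiple of $w$ has the form
$cs^{3/2}+O(s^{5/2})$. As $\theta$ was arbitrary, we conclude that
\begin{equation}\label{jet}
[Z]=1+as+bt+\tfrac12(as+bt)^2-\tfrac12a_2s^2-\tfrac12b_2t^2+\kappa st.
\end{equation}
In particular,
\begin{equation}\label{upper}
\Phi(Z)\le2(a+b)+12(a^2+b^2-ab)-12\kappa.
\end{equation}

Next we use the loops. Let $m$ be the number of essential loops in
$\mathcal C$. Two disjoint essential loops bound an annulus without
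punctures, so all $m$ of them have the same trace $2+\phi$. Let $\ell$
be the linear part of $[\phi]$; when $m=0$, we set $\phi=\ell=s$. Then
\[
[Z]=\E\big[(1+\phi/2)^m\big]
=\E\Big(1+\frac m2[\phi]+\frac{m(m-1)}8\ell^2\Big).
\]
By Lemma~\ref{traces} and \eqref{tripod}, $\Phi(Z)=\E(3m^2-2m)$.
Comparison with \eqref{jet} also gives $as+bt=\frac12\E(m\ell)$. Since
$\ell(1,1)\le1$, we have $\E m\ge2(a+b)$. The function
$\max(0,3x^2-2x)$ is convex and nondecreasing for $x\ge0$, and it
equals $3x^2-2x$ at the integers. Jensen's inequality therefore yields
\[
\Phi(Z)\ge12(a+b)^2-4(a+b).
\]
Together with \eqref{upper}, this gives
\begin{equation}\label{almost}
6ab\le a+b-2\kappa.
\end{equation}

It remains to estimate $\kappa$. In \eqref{kappa}, we substitute
\[
2AD^2C=A(1-A-B-C)DC+AD(1-A-B-C)C
\]
and obtain $\kappa=\tr(ADC-A^2DC-ADC^2-ABDC-ADBC-ADCD)$. With
$H=P_{14}P_{43}$, this reads
\[
\kappa=\tr\Big(\big((\tfrac12-P_{11})H+H(\tfrac12-P_{33})
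-P_{12}P_{24}P_{43}-P_{14}P_{42}P_{23}\big)P_{31}\Big)-\eta.
\]
By \eqref{half} and the Cauchy--Schwarz inequality,
$-\kappa\le\sqrt{a\eta}+\frac12\sqrt{ab}+\eta$. Now \eqref{four}
follows from \eqref{almost}.
\end{proof}

We turn to the setting of Theorem~\ref{kernel}. After composing with
the quantile function of $\nu$, we may assume that $\nu$ is Lebesgue
measure on $(0,1)$ and that $V$ is a weak Chebyshev space of bounded
measurable functions. We identify $0$ with $1$ in order to speak of
arcs, which are allowed to be empty. Let $P$ be the orthogonal
projection from $L^2(0,1)$ onto $V$, and set
\[
L(I,I')=\|\chi_IP\chi_{I'}\|_2^2=\int_I\int_{I'}K(x,y)^2\,dy\,dx.
\]

Inequality \eqref{four} remains true for every partition of the circle
into four consecutive arcs. Indeed, refine the partition into short
subintervals of $(0,1)$, and average the functions of $V$ over them.
When the mesh is small, this gives an $n$-dimensional space of step
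functions. It is a weak Chebyshev subspace of $\R^N$ in the orthonormal
basis of normalized characteristic functions, so Lemma~\ref{blocks}
applies. As the mesh tends to zero, the corresponding projections
converge to $P$ in Hilbert--Schmidt norm.

We can now prove the crossing inequality.

\begin{lemma}\label{crossing}
If $I_1,I_2,I_3,I_4$ are disjoint arcs in cyclic order, then
\[
\min\big(L(I_1,I_3),L(I_2,I_4)\big)\le7/6.
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the supremum of this minimum over all choices of arcs.
By monotonicity, continuity, and compactness, it is attained by four
arcs that partition the circle. We may assume that
$L(I_1,I_3)=L(I_2,I_4)=\Theta$. For if, say, the first number is the
larger one, we shrink $I_1$ in favour of $I_2$. The first number then
decreases continuously to $0$ while the second does not decrease, and
we stop when they meet.

We split $I_4$ into an arc $I'$ adjacent to $I_3$ and an arc $I''$
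adjacent to $I_1$. As the dividing point moves through $I_4$, the
number $L(I_1,I')$ increases from $0$ and $L(I_3,I'')$ decreases to
$0$. We choose the point so that they are equal. The arcs
$I_1,I_3,I',I''$ are in cyclic order, and hence both numbers are at
most $\Theta$. By \eqref{half},
\[
\|P_{14}P_{43}\|_2\le
\|\chi_{I_1}P\chi_{I'}\|_2\,\|\chi_{I'}P\chi_{I_3}\|
+\|\chi_{I_1}P\chi_{I''}\|\,\|\chi_{I''}P\chi_{I_3}\|_2\le\sqrt\Theta.
\]
We thus have $a=b=\Theta$ and $\eta\le\Theta$ in \eqref{four}, whence
$6\Theta^2\le7\Theta$.
\end{proof}

The rest is a weighted form of the usual count of the edges of an
outerplanar graph. Given $\lambda>0$, let $k=\lceil\lambda\rceil$, and
divide $(0,1)$ into consecutive intervals $Q_1,\dots,Q_k$ of length
$1/k$. Put $L_{ij}=L(Q_i,Q_j)$ and $h=\lambda^2/k^2$. Chebyshev's
inequality on each square $Q_i\times Q_j$ gives
\begin{equation}\label{cheb}
(\nu\times\nu)\{|K|>\lambda\}\le\lambda^{-2}\sum_{i,j}\min(h,L_{ij}).
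\end{equation}
For $i<j$, we apply Lemma~\ref{crossing} to
$\bigcup_{i'<i}Q_{i'}$, $Q_i$, $Q_j$, $\bigcup_{j'>j}Q_{j'}$ and find
that
\[
\sum_{j'>j}L_{ij'}\le\frac76\qquad\text{or}\qquad
\sum_{i'<i}L_{i'j}\le\frac76.
\]
Fix $i<k$, and consider the indices $j>i$ for which the first
alternative holds. The smallest of them contributes at most $h$ to the
sum in \eqref{cheb}, and all the others together contribute at most
$7/6$. The same reasoning applies to the second alternative when $j>1$
is fixed. Taking into account the pairs with $i\ge j$, we get
\[
\sum_{i,j}\min(h,L_{ij})\le kh+4(k-1)\Big(h+\frac76\Big)
\le5\lambda+\frac{14}3\lambda<10\lambda,
\]
because $kh\le\lambda$ and $k-1<\lambda$. In view of \eqref{cheb},
Theorem~\ref{kernel} is proved.

\section{Proof of the main theorem: Projections}

From now on, $n\ge2$ and $\Lambda_n=10\log n-\frac12$. We call a
vector positive if all its coordinates are positive.

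\begin{lemma}\label{absolute}
If $P$ is the orthogonal projection onto an $n$-dimensional weak
Chebyshev subspace $V$ of $\R^N$, then $\|\,|P|\,\|\le\Lambda_n$.
\end{lemma}

\begin{proof}
As $|P|$ is symmetric with nonnegative entries, it is enough to
estimate $\langle|P|u,u\rangle$ for positive unit vectors $u$. The
space $\{f/u:f\in V\}$, with the measure $\nu(\{x\})=u_x^2$, has kernel
$K(x,y)=P_{xy}/(u_xu_y)$. Thus
$\langle|P|u,u\rangle=\iint|K|\,d\nu\,d\nu$, while
$\iint K^2\,d\nu\,d\nu=n$. For $n=2$, the Cauchy--Schwarz inequality
suffices. For $n\ge3$, we use the inequality
$|K|\le\min(|K|,r)+K^2/(4r)$ with $r=10n/3$. By Theorem~\ref{kernel},
\[
\iint|K|\,d\nu\,d\nu\le\int_0^r\min\Big(1,\frac{10}\lambda\Big)d\lambda
+\frac n{4r}=10+10\log\frac n3+\frac3{40}<\Lambda_n.\qedhere
\]
\end{proof}

The next lemma, a standard application of Brouwer's theorem, lets us
pass from this average bound to a pointwise one.

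\begin{lemma}\label{fixed}
Let $\sigma\in\R^N$ be a positive probability vector and
$0<\varepsilon<1$. Let $\mathcal U$ be the set of positive unit vectors
$u$ with $u_x^2\ge\varepsilon\sigma_x$ for all $x$. Suppose that
$\Gamma(u)$ is an $N\times N$ matrix with nonnegative entries,
depending continuously on $u\in\mathcal U$, and that
$\|\Gamma(u)\|\le\Lambda$. Then there is a $u\in\mathcal U$ such that
\[
(\Gamma(u)u)_x\le\frac{\Lambda}{1-\varepsilon}\,u_x
\qquad\text{for every }x.
\]
\end{lemma}

\begin{proof}
For $\rho$ in the simplex $\Sigma$ of probability vectors, define
$u\in\mathcal U$ by $u_x^2=\varepsilon\sigma_x+(1-\varepsilon)\rho_x$,
and put $\xi_x(\rho)=(\Gamma(u)u)_x/u_x$. The map that sends $\rho$ to
the point of $\Sigma$ nearest to $\rho+\xi(\rho)$ is continuous, so it
has a fixed point $\rho$. At this point,
$\langle\xi,\rho'-\rho\rangle\le0$ for all $\rho'\in\Sigma$, which
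means that $\max_x\xi_x=\sum_x\rho_x\xi_x$. Therefore,
\[
(1-\varepsilon)\max_x\xi_x\le\sum_xu_x^2\xi_x
=\langle\Gamma(u)u,u\rangle\le\Lambda.\qedhere
\]
\end{proof}

Suppose first that $V\subset\R^N$, and let $1\le p\le\infty$. For a
positive unit vector $u$, let $P_u$ be the orthogonal projection onto
the weak Chebyshev space $u^{1-2/p}V$, products being taken pointwise.
By Lemmas~\ref{absolute} and \ref{fixed}, with $\Gamma(u)=|P_u|$ and
any $\sigma$, we may choose $u$ so that $|P_u|u\le\Lambda u$
coordinatewise, where $\Lambda=\Lambda_n/(1-\varepsilon)$.

Let $\nu(\{x\})=u_x^2$. The operator $f\mapsto u^{-1}P_u(uf)$ is the
orthogonal projection from $L^2(\nu)$ onto $u^{-2/p}V$. By the choice
of $u$, its norm on $L^\infty(\nu)$ is at most $\Lambda$, and by
self-adjointness the same is true on $L^1(\nu)$. The Riesz--Thorin
theorem shows that its norm on $L^p(\nu)$ is at most
$\Lambda^{|1-2/p|}$. Multiplication by $u^{-2/p}$ is an isometry from
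$\ell^p_N$ onto $L^p(\nu)$. We thus obtain a projection $Q$ from
$\ell^p_N$ onto $V$ of norm at most $\Lambda^{|1-2/p|}$. When
$p=\infty$, it is the least squares fit with weights $u_x^2$.

Now let $X$ be compact. By equicontinuity of the unit ball of $V$,
there is a finite set $X_0\subset X$ such that
\begin{equation}\label{norming}
\max_X|f|\le(1+\varepsilon)\max_{X_0}|f|\qquad\text{for all }f\in V.
\end{equation}
We apply the case $p=\infty$ to the restriction of $V$ to $X_0$. The
resulting least squares fit is a projection from $C(X)$ onto $V$ of
norm at most $(1+\varepsilon)\Lambda$. This is less than $10\log n$ for
small $\varepsilon$, and (i) follows.

In (ii), we may assume that $p\ne2$. Let $\mathcal E$ be the
conditional expectation, with respect to $\mu$, for a finite partition
of $X$ by intervals; parts of measure zero are discarded. If the
intervals are short enough, then
$\|f\|_{L^p(\mu)}\le(1+\varepsilon)\|\mathcal Ef\|_{L^p(\mu)}$ for all
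$f\in V$. The natural isometry from the range of $\mathcal E$ onto
$\ell^p_N$ carries $\mathcal EV$ to a weak Chebyshev space. Let $Q$ be
the projection onto $\mathcal EV$ found above. Then
$(\mathcal E|_V)^{-1}Q\mathcal E$ is a projection from $L^p(\mu)$ onto
$V$ of norm at most $(1+\varepsilon)\Lambda^{|1-2/p|}$. Since
$\Lambda_n<10\log n$, we get (ii) by taking $\varepsilon$ small.

\section{Proof of the main theorem: Bases}

By \eqref{norming} with $\varepsilon=1/4$, it is enough to prove (iii)
for $V\subset\R^N$, with $800$ in place of $1000$. We will apply
L\"owdin's symmetric orthogonalization \cite{Lo50} to a Lagrange basis,
with a weight provided by Lemma~\ref{fixed}.

Choose $S=\{x_1,\dots,x_n\}$ so that $\Delta_S$ is maximal. By Cramer's
rule, the functions $l_j\in V$ with $l_j(x_i)=\delta_{ij}$ satisfy
$|l_j|\le1$. Let $\sigma$ be a positive probability vector with
$\sigma_{x_j}\ge1/(2n)$ for all $j$, and let $\mathcal U$ be as in
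Lemma~\ref{fixed}, with $\varepsilon=1/2$. For $u\in\mathcal U$, we
introduce the $N\times n$ matrix $Y=(u_xl_j(x))$ and set $G=Y^TY$. Then
\begin{equation}\label{gram}
\|Y\|_2\le\sqrt n\qquad\text{and}\qquad G\ge\frac1{4n}.
\end{equation}
The matrix
\begin{equation}\label{lowdin}
O=YG^{-1/2}=\frac2\pi\int_0^\infty Y(G+r^2)^{-1}\,dr
\end{equation}
depends continuously on $u$, and its columns form an orthonormal basis
for $uV$.

For $r>0$, consider the space $\{(Yc,rc):c\in\R^n\}\subset\R^{N+n}$.
The coordinate $rc_j$ is a positive multiple of $(Yc)_{x_j}$. If we
place it immediately after that coordinate, for each $j$, we therefore
get a weak Chebyshev space of dimension $n$. The orthogonal projection
onto this space contains $rY(G+r^2)^{-1}$ as a submatrix. By
Lemma~\ref{absolute},
\[
\big\|\,|Y(G+r^2)^{-1}|\,\big\|\le\Lambda_n/r.
\]
We use this bound when $n^{-3/2}\le r\le n^{1/2}$. For other $r$, we
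use the Hilbert--Schmidt norm, which by \eqref{gram} is at most
$\sqrt n\min(4n,r^{-2})$. Integration in \eqref{lowdin} gives
\[
\|\,|O|\,\|\le\frac2\pi\big(4+2\Lambda_n\log n+1\big)\le20(\log n)^2.
\]

We now apply Lemma~\ref{fixed} to $\Gamma(u)=|O|\,|O|^T$. It yields a
vector $u\in\mathcal U$ for which the positive vector $d=|O|^Tu$
satisfies $|O|d\le800(\log n)^4u$. The functions
\[
f_j(x)=\frac{O_{xj}\,d_j}{u_x},\qquad j=1,\dots,n,
\]
form a basis for $V$, and $\sum_j|f_j(x)|\le800(\log n)^4$ for every
$x$. This gives the right inequality in (iii). If $f=\sum_jc_jf_j$,
then the orthonormality of the columns of $O$ implies that
\[
|c_j|\,d_j=\Big|\sum_xO_{xj}u_xf(x)\Big|\le d_j\|f\|_\infty,
\]
which is the left inequality.

\section{Proof of the main theorem: Sharpness}

The lower bounds are classical. Let $V$ be the space of real
trigonometric polynomials of degree at most $k$, and set $n=2k+1$. This
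is a Haar space on the circle and a weak Chebyshev space on $[0,2\pi]$.
Let $Q$ be a projection onto $V$, either from $C[0,2\pi]$ or from
$L^1(0,2\pi)$, and let $T_\theta$ denote translation of periodic
functions by $\theta$. Testing on sines and cosines, we find that
\[
\int_0^{2\pi}T_{-\theta}QT_\theta f\,\frac{d\theta}{2\pi}
\]
is the $k$th partial sum of the Fourier series of $f$. In either case,
the norm of $Q$ is therefore at least the number \eqref{lebesgue}.

For a Haar space on an interval, of any dimension $n$, we may take the
algebraic polynomials of degree less than $n$. By the
Kharshiladze--Lozinskii theorem \cite[Chapter 6]{Ch66}, every
projection from $C[-1,1]$ onto this space has norm at least
$(2/\pi^2)\log n-O(1)$. Hence the order $\log n$ cannot be improved.

\end{document}
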